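\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remarks}
\newtheorem*{method}{Description of the method}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bA}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\nm}[1]{\Vert #1\Vert}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
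\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Localisation for Delone--Bernoulli operators]{Almost exponential dynamical localisation for Delone--Bernoulli operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger operators in $\RR^d$ with an arbitrary bounded background potential and i.i.d.\ coupling constants at the points of a Delone set. The coupling constants may be Bernoulli variables with any parameter. In every dimension we prove localisation up to an energy strictly above the bottom of the essential spectrum. The expected eigenfunction correlator decays like $\exp(-r/(\log r)^A)$ in the distance $r$, and exponentially if $d=1$. For $d\ge2$ only polynomial decay with a small exponent was known, even in the periodic case. The new ingredient is a Wegner estimate with stretched exponential probability for singular distributions. It also improves the log-H\"older continuity of the density of states to a stretched exponential modulus.
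\end{abstract}

\maketitle

\section{Introduction}

Bloch theory fails for quasicrystals because their atoms are not arranged periodically. It fails for substitutional alloys because the sites are occupied at random by atoms of finitely many species. The Delone--Bernoulli operators of M\"uller and Rojas-Molina \cite{MRM} combine the two features. One expects that an electron of low energy in such a medium has an exponentially small chance of being found far from its starting point. We prove this in one dimension and, up to a logarithm in the exponent, in all higher dimensions.

We write $\Lambda_L(x)$ for the open cube of side $L$ and $B_L(x)$ for the open ball of radius $L$ about $x\in\RR^d$.

\begin{defn}
A set $D\subset\RR^d$ is an $(r,R)$-\emph{Delone set} if every cube $\Lambda_r(x)$ contains at most one of its points and every cube $\Lambda_R(x)$ at least one.
\end{defn}

The operators in question are $H_\om=-\Delta+V_0+\sum_{\gamma\in D'}\om_\gamma u(\cdot-\gamma)$, where $D'$ is a Delone set and $V_0$ is bounded. The main example is $V_0=V_D:=\sum_{\gamma\in D}u(\cdot-\gamma)$ for a second Delone set $D$. What is known at low energies depends on the law of $\om_\gamma$ and on the geometry.

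(i) For $D'=\ZZ^d$ and a regular law, the expected eigenfunction correlator decays like $e^{-r^\zeta}$ for every $\zeta<1$ by the bootstrap multiscale analysis \cite{GK1}. For bounded densities it decays exponentially \cite{AENSS}.

(ii) For singular laws, $D'=\ZZ^d$ and periodic $V_0$, the case $d=1$ is treated in \cite{DSS}. In higher dimensions, localisation is due to Bourgain and Kenig \cite{BKe}, and the strongest results are those of Germinet and Klein \cite[Thm.~1.2, Cor.~1.4]{GK2}. Their estimates at scale $L$ fail with probability $L^{-pd}$, where $p<3/8$. Accordingly, the position moment of order $bd$ is known to have a finite expectation only when raised to a power $s<p/(b+1/2)$, and the integrated density of states is log-H\"older continuous. The multiscale analyses for the Bernoulli model on the lattice \cite{DS,LZ,Hu}, recently extended to all dimensions by Li, Liu and Zhang \cite{LLZ}, also have polynomial probability estimates.

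(iii) For $V_0=V_D$ and Bernoulli variables with $\PP(\om_\gamma=0)=\beta$, \cite[Thm.~3.2]{MRM} gives almost sure dynamical localisation, with decay $e^{-Mr^\vartheta}$ for some $\vartheta\in(0,1)$, in an interval starting at $\inf\sigma(H_D)$. If $d=1$, then $\beta$ has to be small. The interval need not reach the essential spectrum. An initial length-scale estimate for non-periodic backgrounds is also proved in \cite{ST}. For discrete one-dimensional models without stationarity see \cite{GoK}.

Theorem~\ref{t:main} below improves on (ii) and (iii) in three respects. It gives the decay $\exp(-r/(\log r)^A)$ in expectation, so that singular laws now enjoy the bounds of \cite{GK1}. It holds for all $\beta$ in $d=1$, with exponential decay. Finally, its energy interval always contains the bottom of the essential spectrum in its interior.

As in \cite{BKe}, we use quantitative unique continuation to find sites that influence a resonance. We replace Sperner's lemma, which is the source of the polynomial bounds, by an exposure of the potential in successive layers. The idea of removing resonances by randomness at increasing distances appears in Imbrie's work \cite{Im} on lattice models whose law has many atoms. Ordered exposure and martingale bounds are used on the lattice in \cite{LSZ,LLZ}. Our reduction to two-valued variables is a simple variant of the Bernoulli decomposition of \cite{AGKW}.

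Section~\ref{s:model} describes the model. Section~\ref{s:dl} contains the main result and the initial length-scale estimate. The central part is Section~\ref{s:weg}, where we prove the Wegner estimate. It is used in Section~\ref{s:msa} for the multiscale analysis and in Section~\ref{s:ef} for the proof of the main theorem. Appendix~\ref{s:app} identifies the bottom of the essential spectrum.

\section{Randomisation of Delone operators}\label{s:model}

\begin{defn}\label{d:model}
Let $d\ge1$, let $D'$ be an $(r',R')$-Delone set and let $V_0\in L^\infty(\RR^d)$ be real. A \emph{Delone--Anderson operator} is the random operator
\[
H_\om:=H_0+V_\om,\qquad H_0:=-\Delta+V_0,\qquad V_\om:=\sum_{\gamma\in D'}\om_\gamma u_\gamma,\qquad u_\gamma:=u(\cdot-\gamma),
\]
in $L^2(\RR^d)$, where
\begin{enumerate}
\item[(i)] $u_-\chi_{\Lambda_{\delta_-}(0)}\le u\le\chi_{\Lambda_{\delta_+}(0)}$ for some $u_-,\delta_\pm>0$;
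\item[(ii)] the $\om_\gamma$ are i.i.d.\ with a law $\mu$ that is not a point mass and satisfies $0\in\supp\mu\subset[0,1]$.
\end{enumerate}
\end{defn}

The Delone--Bernoulli operators of \cite{MRM} are the case $V_0=V_D$, $\supp\mu=\{0,1\}$. We put $E_\ess:=\inf\sigma_\ess(H_0)$. The \emph{parameters} are $d,\nm{V_0}_\infty,r',R',u_-,\delta_\pm$ and $\mu$. Unless stated otherwise, constants $c,C>0$ depend only on them.

The points of $D'$ are called \emph{sites}, and those of $\ZZ^d$ \emph{lattice points}. We fix $\kappa>0$ such that
\begin{equation}\label{kappa}
\PP(\om_\gamma-\tilde\om_\gamma\ge\kappa)\ge\kappa
\end{equation}
for an independent copy $\tilde\om$ of $\om$. In particular, $\PP(\om_\gamma\ge\kappa)\ge\kappa$. Let $\rho_+:=\sqrt d\,(1+\delta_+)$ and $\rho_-:=\min\{\delta_-/2,1/24\}$. If $x_\gamma$ is a lattice point nearest to $\gamma$, then $\supp u_\gamma\subset B_{\rho_+}(x_\gamma)$.

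We write $\chi_x:=\chi_{\Lambda_1(x)}$ and $\nm\vp_O:=\nm{\chi_O\vp}$. Test functions and eigenfunctions are taken to be real. We shall use two standard facts for bounded $\lambda$. First,
\begin{equation}\label{int}
\nm{\nabla\vp}_O\le C\big(\nm\vp_{O'}+\nm{(H_\om-\lambda)\vp}_{O'}\big)
\end{equation}
if $O'$ contains the $\frac12$-neighbourhood of $O$. Second, $\tr\chi_x\chi_{(-\infty,\lambda]}(H_\om)\chi_x\le C$, and the Dirichlet restriction of $H_\om$ to an open subset of a ball of radius $R\ge1$ has at most $CR^d$ eigenvalues below $\lambda$.

We also need the quantitative unique continuation principle in the following form.

\begin{thm}[{\cite[Thm.~3.2]{BKl}, see also \cite[Thm.~2.1]{Kl}}]\label{t:ucp}
Let $O\subset\RR^d$ be open, $V$ real and bounded, $\psi\in H^2(O)$ real, and $\Theta\subset O$ bounded and measurable with $\nm\psi_\Theta>0$. Let $\dist(z,\Theta)\ge1$, $Q:=\sup_{y\in\Theta}|y-z|$ and $B_{6Q+2}(z)\subset O$. Then
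\[
\nm\psi^2_{B_{\rho_-}(z)}+\nm{(-\Delta+V)\psi}_O^2\ge(\rho_-/Q)^{C(Q^{4/3}+\log(\nm\psi_O/\nm\psi_\Theta))}\nm\psi_\Theta^2,
\]
where $C$ depends only on $d$ and on a bound for $\nm V_\infty$.
\end{thm}

\section{Dynamical localisation at the bottom of the essential spectrum}\label{s:dl}

\begin{defn}
The \emph{eigenfunction correlator} of an interval $I$ is
\[
Q_\om(x,y;I):=\sup_{|f|\le1}\nm{\chi_xf(H_\om)\chi_I(H_\om)\chi_y}_1,
\]
where $f$ runs over Borel functions and $\nm\cdot_1$ is the trace norm.
\end{defn}

\begin{thm}\label{t:main}
Let $H_\om$ be as in Definition~\ref{d:model} and $A:=32(d+7)$. There are $\eta,m>0$, depending only on the parameters, such that the following holds for $E_*:=E_\ess+\eta$ and $I:=[-\nm{V_0}_\infty,E_*]$. The constants $c,C$ in this statement may depend on $V_0$.
\begin{enumerate}
\item[(i)] Almost surely, $\inf\sigma_\ess(H_\om)=E_\ess$, the spectrum of $H_\om$ in $I$ is pure point, and every eigenfunction $\psi$ with eigenvalue in $I$ obeys $\nm{\chi_x\psi}\le C_\psi e^{-m|x|/4}$.
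\item[(ii)] For all $x,y\in\RR^d$,
\[
\EE\,Q_\om(x,y;I)\le C\exp\Big(-\frac{|x-y|}{\log^A(e+|x-y|)}\Big).
\]
\item[(iii)] If $d=1$, then $\EE\,Q_\om(x,y;I)\le Ce^{-c|x-y|}$.
\item[(iv)] For all $x\in\RR^d$, $\tau\ge3$ and all intervals $J\subset I$ of length $e^{-\tau}$,
\[
\EE\tr\chi_x\chi_J(H_\om)\chi_x\le C\exp\big(-\tau^{3/4}/(\log\tau)^A\big).
\]
\end{enumerate}
\end{thm}

\begin{rem}
(a) The interval $I$ contains all of $\sigma(H_\om)$ below $E_*$. By (ii), the sum
$\sum_{x,y\in\ZZ^d}(1+|x|)^{-2d}e^{|x-y|^\vartheta}Q_\om(x,y;I)$
is almost surely finite for every $\vartheta<1$. This contains \cite[Thm.~3.2]{MRM}. Since $Q_\om$ is bounded, (ii) also gives
\[
\EE\sup_{t\in\RR}\big\Vert(1+|X|)^pe^{-itH_\om}\chi_I(H_\om)\chi_0\big\Vert_1^s<\infty\qquad\text{for all }p,s>0,
\]
where $X$ is the position operator. In the periodic case, (iv) is a modulus of continuity for the integrated density of states.

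(b) We expect (iii) to hold in every dimension, but we do not prove this. The logarithm in (ii) appears because our layers must be thick enough to be good at all of their polynomially many points. We have not optimised $A$.

(c) Let $D$ be any Delone set and take $V_0=V_D$, $D'=D+v$ with a small $v\ne0$, and Bernoulli variables. With positive probability $\om$ vanishes in $\Lambda_n(0)$. Hence there are Delone sets $D_n$ which agree with $D$ in $\Lambda_n(0)$ and whose operators are localised up to a fixed energy above the bottom of their essential spectrum. This sharpens the denseness result of \cite[Sect.~4.1]{MRM}.
\end{rem}

\begin{method}
We cut space into concentric layers and count, for each layer, the independent approximate solutions that decay across it. This number can increase only at the rare places where the estimates at a smaller scale fail. While it is positive, the change of a single well-chosen coupling constant forces it to move. So it vanishes in most layers, with probability almost exponentially close to one. On the other hand, an approximate eigenfunction decays, inwards or outwards, across almost every layer in which it is not negligible. This bounds the number of such layers.
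\end{method}

It is convenient to define good points without boundary conditions. Given $m\in(0,1]$, put $m_L:=m(1+L^{-1/8})$.

\begin{defn}
Partition $\RR$ into the intervals $e^{-3L}[k,k+1)$, $k\in\ZZ$. A point $x\in\ZZ^d$ is \emph{$(L,\lambda)$-good} if
\begin{equation}\label{good}
\nm\vp_{B_{\rho_+}(x)}\le e^{-m_LL}\nm\vp_{B_L(x)}+e^{\sqrt L}\nm{(H_\om-\lambda')\vp}_{B_L(x)}
\end{equation}
for all $\vp\in H^2(\RR^d)$ and all $\lambda'$ in the interval containing $\lambda$. Otherwise it is \emph{bad}.
\end{defn}

This property depends only on the potential in $B_L(x)$. For large $L$ it suffices to verify \eqref{good} at one energy within $e^{-3L}$ of $\lambda$, with $\frac12e^{-m_LL}$ in place of $e^{-m_LL}$.

\begin{thm}\label{t:msa}
There are $m,\eta,L_0>0$, depending only on the parameters, and a ball $K=B_{R_0}(0)$ such that
\begin{equation}\label{msa}
\PP\big(x\text{ is }(L,\lambda)\text{-bad}\big)\le e^{-L^{1/4}}
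\end{equation}
for all $L\ge L_0$, $\lambda\in I$ and $x\in\ZZ^d$ with $B_{4L}(x)\cap K=\emptyset$.
\end{thm}

The proof is an induction, which is completed in Section~\ref{s:msa}. We begin with the initial length-scale estimate. It combines a small spectral gap with a percolation argument, and for this reason needs no condition on $\mu$ when $d=1$.

\begin{lem}\label{l:ilse}
There is $m\in(0,1]$ such that the following holds for all large $L$. Let $-\nm{V_0}_\infty-1\le E_1\le\nm{V_0}_\infty$, and suppose that $H_0\ge E_1$ on functions supported in $B_{4L}(x)$. Then, with probability at least $1-e^{-L^{1/4}}$, we have $H_\om\ge E_1+e^{-\sqrt L}$ on functions supported in $\overline{B_L(x)}$, and \eqref{good} holds with $\frac12e^{-m_LL}$ for all $\lambda'\in[-\nm{V_0}_\infty-1,E_1]$.
\end{lem}

\begin{proof}
Let $\vp_0>0$ be the Dirichlet ground state of $H_0$ in $B_{4L}(x)$. Its eigenvalue lies in $[E_1,C]$. Harnack's inequality gives $\vp_0(y)\le e^{C(1+|y-y'|)}\vp_0(y')$ in $B_{2L}(x)$. For $f=\vp_0g$ supported in $\overline{B_L(x)}$, the ground-state representation yields
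\[
\ip{f,(H_\om-E_1)f}\ge\int\vp_0^2\big(|\nabla g|^2+V_\om g^2\big).
\]
Call a cube \emph{occupied} if it contains $\Lambda_{\delta_-}(\gamma)$ for a site with $\om_\gamma\ge\kappa$. A cube of large side $s$ is unoccupied with probability at most $e^{-cs}$, independently for disjoint cubes. On an occupied cube, Poincar\'e's inequality gives $\int g^2\le Cs^{d+2}\int(|\nabla g|^2+V_\om g^2)$. If $s\le L^{1/3}$, the cube therefore contributes at least $e^{-Cs}\int f^2$.

Tile $\RR^d$ once by cubes of side $L^{1/3}$ and once by \emph{cells} of a large fixed side $s_0$. Let $O$ be the union of the closed occupied cells. With probability $1-CL^de^{-cL^{1/3}}$, all cubes of the first tiling that meet $B_L(x)$ are occupied. Averaging the two lower bounds, we then obtain
\begin{equation}\label{gap}
H_\om-E_1\ge2c_0^2\chi_O+e^{-CL^{1/3}}
\end{equation}
on such functions $f$, with $c_0>0$ independent of $L$. This proves the first claim.

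A cell is \emph{safe} if it and all its neighbours are occupied. Let $n:=\lfloor L/(2\sqrt d\,s_0)\rfloor$. A path from $B_{\rho_+}(x)$ to the complement of $B_{L-3}(x)$ meets a connected family of $n$ cells, one of which meets $B_{\rho_+}(x)$. There are at most $C_d^n$ such families. The probability that one of them has $n/2$ unsafe cells is at most $(2C_d)^n(3^de^{-cs_0})^{n/(2\cdot5^d)}\le e^{-n}$, if $s_0$ is large. Outside this event, every such path has length at least $3^{-d}s_0n/2$ inside $O$.

Let $-F(y)/c_0$ be the infimum of the length inside $O$ of paths from $B_{\rho_+}(x)$ to $y$. Then $|\nabla F|\le c_0\chi_O$, $F=0$ on $B_{\rho_+}(x)$, and $F\le-3mL$ outside $B_{L-3}(x)$ for a suitable $m\in(0,1]$. With $T=H_\om-\lambda'$, Agmon's identity and \eqref{gap} give
\[
\ip{e^{2F}f,Tf}=\ip{e^Ff,(T-|\nabla F|^2)e^Ff}\ge e^{-CL^{1/3}}\nm{e^Ff}^2.
\]
Take $f=\theta\vp$, where $\theta$ is a smooth cut-off between the radii $L-3$ and $L-2$. By \eqref{int},
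\[
\nm\vp_{B_{\rho_+}(x)}\le Ce^{CL^{1/3}}\big(\nm{T\vp}_{B_L(x)}+e^{-3mL}\nm\vp_{B_L(x)}\big).
\]
This proves the second claim.
\end{proof}

We now fix the constants. Take $m$ from Lemma~\ref{l:ilse}. Choose $L_0$ so large that all requirements on the size of $\ell$ and $L$ in Sections~\ref{s:weg} and~\ref{s:msa} are met; they involve only the parameters. Put
\[
L_1:=\exp(L_0^{1/8}),\qquad\eta:=e^{-4L_1},\qquad E_1:=E_\ess-\eta.
\]
By Persson's formula \eqref{persson}, there is $K=B_{R_0}(0)$ such that $H_0\ge E_1$ on functions supported outside $K$. Since $2\eta\le e^{-3L_1}$, Lemma~\ref{l:ilse} proves \eqref{msa} for $L\in[L_0,L_1]$. For these $L$ and $B_{4L}(x)\cap K=\emptyset$ it also gives
\begin{equation}\label{pos}
\PP\big(H_\om\ge E_*\text{ on functions supported in }\overline{B_L(x)}\big)\ge1-e^{-L^{1/4}}.
\end{equation}

\section{A Wegner estimate for singular distributions}\label{s:weg}

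In this section we fix $x_0\in\ZZ^d$ and $R\ge L_1$, and we put
\[
\ell:=(\log R)^8,\qquad w:=\lceil\ell^2\rceil,\qquad\eps:=e^{-m\ell/2},\qquad b:=e^{2\sqrt\ell}.
\]
We assume that \eqref{msa} is known for the scales in $[L_0,\ell]$, and that either $B_{2R}(x_0)\cap K=\emptyset$ or $\ell\ge R_0$. At these scales, \eqref{msa} then applies to all lattice points of $B_{R+d}(x_0)$ outside a ball $K'$ of radius $5\ell$.

Let $\lambda\in I$, $T:=H_\om-\lambda$ and $\delta\in[e^{-R},e^{-4\ell}]$. Let $Z=Z(\lambda)$ be the number of $(\ell,\lambda)$-bad lattice points in $B_{R+d}(x_0)$. Let $\cD$ be the space of real functions in $H^2(\RR^d)$ supported in $\overline{B_R(x_0)}$.

\subsection{Counting decaying solutions}

Choose an orientation $h(x)=|x-x_0|$ or $h(x)=-|x-x_0|$. For $j\in\ZZ$ let
\[
U_j:=\{h<jw\},\qquad S_j:=U_{j+1}\setminus U_j,\qquad S_j^+:=S_{j-1}\cup S_j\cup S_{j+1}.
\]
Up to null sets, both orientations give the same \emph{layers} $S_j$, in opposite order. Let $z_j$ count those of the $Z$ bad points whose unit cube meets $S_j$. The layer is \emph{good} if $z_j=0$. For $i\le k$ we define seminorms on $\cD$ by $a_j(\vp):=\nm\vp_{S_j}$ and
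\begin{align*}
\cE_{i,k}(\vp)^2&:=\delta\nm\vp^2_{U_{k+2}}+\delta^{-1}\nm{T\vp}^2_{U_i}+b^2\nm{T\vp}^2_{U_{k+2}\setminus U_i},\\
N_j(\vp)^2&:=a_{j+1}(\vp)^2+\cE_{j,j}(\vp)^2.
\end{align*}
Since $\delta^{-1}\ge b^2$, the seminorm $\cE_{i,k}$ is non-decreasing in both indices. Hence
\begin{equation}\label{Nstep}
N_{j-1}^2\le a_j^2+N_j^2.
\end{equation}

\begin{defn}
The \emph{index} $q_j$ is the largest dimension of a subspace $X\subset\cD$ such that $N_j<a_j$ on $X\setminus\{0\}$.
\end{defn}

The index $q_j$ depends only on the potential in $U_{j+2}$. It vanishes for very negative $j$, because $a_j$ does.

\begin{lem}\label{l:three}
\textup{(i)} If $S_j$ is good, then for all $\vp\in\cD$
\begin{equation}\label{three}
a_j(\vp)\le\eps\big(a_{j-1}(\vp)+a_{j+1}(\vp)\big)+\tfrac b{10}\nm{T\vp}_{S_j^+},
\end{equation}
and $N_j(\vp)\le a_j(\vp)$ implies $N_{j-1}(\vp)\le2\eps a_{j-1}(\vp)$.

\textup{(ii)} For every $j$ we have $q_j\le q_{j-1}+Cz_j$.
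\end{lem}

\begin{proof}
Square \eqref{good} and sum over the unit cubes meeting $S_j$. This gives
\[
a_j(\vp)\le C\ell^{d/2}\big(e^{-m\ell}\nm\vp_{S_j^+}+e^{\sqrt\ell}\nm{T\vp}_{S_j^+}\big),
\]
and hence \eqref{three}. If $N_j\le a_j$, then $a_j\le\eps a_{j-1}+(\eps+\frac1{10})a_j$. Thus $a_j\le\frac54\eps a_{j-1}$, and \eqref{Nstep} completes the proof of (i). This last step uses only $\eps\le\frac1{10}$.

For (ii), divide the unit cube of each of the $z_j$ bad points $x$ into $n^d$ equal cubes. If $\vp$ has mean zero on each of them, Poincar\'e's inequality and \eqref{int} give
\[
\nm\vp_{\Lambda_1(x)}\le Cn^{-1}\big(\nm\vp_{\Lambda_2(x)}+\nm{T\vp}_{\Lambda_2(x)}\big).
\]
For a large constant $n$, inequality \eqref{three} therefore holds with $\frac1{10}$ in place of $\eps$ on a subspace of codimension at most $n^dz_j$. On this subspace, $N_j<a_j$ implies $N_{j-1}<a_{j-1}$.
\end{proof}

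In particular, the indices are finite. Since they are non-negative integers and $\sum_jz_j\le2Z$,
\begin{equation}\label{changes}
\#\{j:q_j\ne q_{j-1}\}\le CZ.
\end{equation}
The next lemma says that a subspace of maximal dimension approximates every decaying approximate solution.

\begin{lem}\label{l:approx}
Let $S_j,\dots,S_k$ be good. Let $X\subset\cD$ have dimension $q_{j-1}$, and suppose that $N_{j-1}<a_{j-1}$ and $N_k\le2\eps a_k$ on $X\setminus\{0\}$. Then for every $\vp\in\cD$ there is $\psi\in X$ with
\[
\max_{j-1\le i\le k}a_i(\vp-\psi)\le C\big(\eps a_k(\vp)+a_{k+1}(\vp)+\cE_{j-1,k}(\vp)\big).
\]
\end{lem}

\begin{proof}
Write $\cE:=\cE_{j-1,k}$. We may assume $\vp\notin X$. By maximality, the span of $X$ and $\vp$ contains some $f\ne0$ with $a_{j-1}(f)\le N_{j-1}(f)$. As $f\notin X$, we may take $f=\vp-\psi$ with $\psi\in X$.

Let $M:=\max_{j\le i\le k}a_i(f)$. Then $a_{j-1}(f)\le M+\cE(f)$, and \eqref{three} yields
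\[
M\le\eps\big(2M+\cE(f)+a_{k+1}(f)\big)+\tfrac1{10}\cE(f).
\]
So $M\le a_{k+1}(f)+\cE(f)$. Finally,
$a_{k+1}(\psi)+\cE(\psi)\le2N_k(\psi)\le4\eps(a_k(\vp)+M)$,
and the term $4\eps M$ can be absorbed.
\end{proof}

\subsection{Changing one coupling constant}

The following notion plays the r\^ole of the free sites of \cite{BKe}.

\begin{defn}
A site $\gamma$ is \emph{free} for $\om$ if, for every real $f\in L^2$ supported in $\supp u_\gamma$, there is a real $g\in H^2(\RR^d)$ supported in $\overline{B_\ell(x_\gamma)}$ with
\begin{equation}\label{free}
\nm g\le e^{\sqrt\ell}\nm f,\qquad\nm{Tg-f}\le e^{-m\ell}\nm f,\qquad\ip{f,g}\ge-\tfrac14\nm f^2.
\end{equation}
\end{defn}

\begin{lem}\label{l:free}
If $x_\gamma\in B_R(x_0)\setminus K'$, then $\gamma$ is free with probability at least $1-\kappa/2$.
\end{lem}

\begin{proof}
Let $\ell_k:=2^{-k}\ell$ for $0\le k\le n$, where $\ell_n\in[L_0,2L_0)$. By \eqref{msa} and \eqref{pos}, with probability at least $1-\kappa/2$ the point $x_\gamma$ is $(\ell_k,\lambda)$-good for all $k$, and $T\ge0$ on functions supported in $\overline{B_{\ell_n}(x_\gamma)}$.

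Let $B:=B_{\ell_k}(x_\gamma)$. By \eqref{good} and the Hahn--Banach theorem, applied to the functional $(\chi_B\vp,\chi_BT\vp)\mapsto\ip{f,\vp}$, there are $e_k,g_k\in L^2(B)$ with
\[
\ip{f+e_k,\vp}=\ip{g_k,T\vp}\quad\text{for all }\vp\in H^2(\RR^d),\qquad\nm{e_k}\le e^{-m\ell_k}\nm f,\quad\nm{g_k}\le e^{\sqrt{\ell_k}}\nm f.
\]
Since $T$ is self-adjoint, $g_k\in H^2(\RR^d)$ and $Tg_k=f+e_k$. Consequently,
\[
\ip{f,g_k}-\ip{f,g_{k+1}}=\ip{e_k,g_{k+1}}-\ip{e_{k+1},g_k},\qquad\ip{f,g_n}\ge-\ip{e_n,g_n}.
\]
Summing, $\ip{f,g_0}\ge-3\sum_{k\le n}e^{-m\ell_k+\sqrt{2\ell_k}}\nm f^2\ge-\frac14\nm f^2$. Take $g=g_0$.
\end{proof}

Let $P:=w^3$. A \emph{block} consists of the layers $S_j$ with $iP\le j\le(i+1)P$. It is \emph{admissible} if these layers have positive volume, lie in $\overline{B_R(x_0)}$ and do not meet $K'$. It is \emph{stalled} if $q_j$ is constant and positive on it. In the next lemma we relabel the layers of the block as $S_0,\dots,S_P$.

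\begin{lem}\label{l:swap}
Consider an admissible block, and let $\Gamma$ be the set of sites for which $\supp u_\gamma$ meets $S_4\cup\dots\cup S_{P-4}$. For any fixed values of $\om_\gamma$, $\gamma\notin\Gamma$, the block is stalled with probability at most $1-w^{-d-4}$.
\end{lem}

\begin{proof}
Let $\tilde\om$ be an independent copy of $\om$ on $\Gamma$. Let $\om^\gamma$ be $\om$ with $\om_\gamma$ replaced by $\tilde\om_\gamma$. We introduce two events:
\begin{itemize}
\item[$\cG$:] the layers $S_5,\dots,S_{P-5}$ are good;
\item[$\cF$:] within distance $w/4$ of every lattice point in these layers there is a site $\gamma$ which satisfies $\om_\gamma-\tilde\om_\gamma\ge\kappa$ and is free for $\om^\gamma$.
\end{itemize}
They involve only sites in $\Gamma$. By \eqref{kappa} and Lemma~\ref{l:free}, a given site has the two properties in $\cF$ with probability at least $\kappa/2$. Near each lattice point there are $\ell/10$ sites at mutual distance $3\ell$ or more, and for them these events are independent. Moreover,
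\begin{equation}\label{vol}
\text{the block meets at most }\exp(C\ell^{1/8})\text{ unit cubes }\Lambda_1(x),\ x\in\ZZ^d.
\end{equation}
Hence $\PP(\cG^c)+\PP(\cF^c)\le p_0:=\exp(-\ell^{1/4}/2)$.

Let $\cA$ be the event that $\cG$ holds and the block is stalled. We will show that
\begin{equation}\label{inj}
\PP(\cA\cap\cF)\le M\,\PP(\cA^c),\qquad M:=Cw^{d+3}.
\end{equation}
If $p$ is the probability that the block is not stalled, this gives $1-p\le M(p+p_0)+p_0$. Thus $p\ge1/(2M+2)\ge w^{-d-4}$, as claimed.

To prove \eqref{inj}, condition on the unordered pairs $\{\om_\gamma,\tilde\om_\gamma\}$, $\gamma\in\Gamma$. Then $\om$ is uniformly distributed on a finite set and determines $\tilde\om$, and the maps $\om\mapsto\om^\gamma$ are involutions of this set. It suffices to assign to every $\om\in\cA\cap\cF$ a site $\gamma$ with $\om^\gamma\notin\cA$, in such a way that each configuration arises as $\om^\gamma$ at most $M$ times.

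\smallskip\noindent\emph{Step 1: choice of a layer.}
For every $\om\in\cA$ fix a subspace $X_\om\ne\{0\}$ of dimension $q_{P-5}$ on which $N_{P-5}<a_{P-5}$. By Lemma~\ref{l:three}(i),
\begin{equation}\label{decay}
0<a_{i+1}\le N_i\le2\eps a_i\quad\text{on }X_\om\setminus\{0\},\qquad4\le i\le P-6.
\end{equation}
As the index is constant on the block, Lemma~\ref{l:approx} applies to $X_\om$ whenever $5\le j\le k\le P-6$.

For multiples $k$ of $40$ in $[80,P-6]$, put
\[
G_k(\om):=\min_{\psi\in X_\om\setminus\{0\}}\log\frac{a_{k-40}(\psi)}{a_k(\psi)}.
\]
From \eqref{decay} and $\delta^{1/2}a_{k-40}\le N_k$ we get
\begin{equation}\label{Gbound}
1\le G_k(\om)\le\exp(\ell^{1/8}).
\end{equation}
Start with $k=80$. Whenever $G_{k+40i}<G_k/2$ for some $1\le i\le4w^2$, replace $k$ by $k+40i$. By \eqref{Gbound} this happens at most $2\ell^{1/8}$ times, so we stay well inside the block. Let $k=k(\om)$ be the final value, $G:=G_k(\om)$ and $k':=k+160w^2+1\le P-6$. Then
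\begin{equation}\label{steep}
a_{k'-1}\le e^{-2w^2G}a_k\quad\text{on }X_\om.
\end{equation}

\smallskip\noindent\emph{Step 2: choice of a site.}
Group the configurations in $\cA$ according to $k(\om)$ and the values of $\om$ at the sites for which $\supp u_\gamma$ meets $U_{k+2}$. In each group choose $\om^0$ minimising $G_k$, and $\vp^0\in X_{\om^0}$ attaining $G_k(\om^0)$ with $a_k(\vp^0)=1$. By \eqref{vol} we can choose a lattice point $z$ with $\nm{\vp^0}_{\Lambda_1(z)\cap S_k}\ge\exp(-C\ell^{1/8})$. The point $z$ depends only on the group.

Let $\om\in\cA\cap\cF$ belong to this group. The seminorm $N_k$ is the same for $\om$ and $\om^0$, so $N_k(\vp^0)\le2\eps$. Lemma~\ref{l:approx} provides $\psi\in X_\om$ with $a_i(\vp^0-\psi)\le C\eps$ for $k-40\le i\le k$. Therefore
\begin{equation}\label{psi}
a_k(\psi)\le2,\qquad a_{k-40}(\psi)\le2e^G,\qquad\nm\psi_{\Lambda_1(z)}\ge\exp(-C\ell^{1/8}).
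\end{equation}
Follow the ray from $x_0$ through $z$ to the middle of $S_{k+4}$, and take the site $\gamma$ supplied by $\cF$ for a nearest lattice point. Then $\overline{B_\ell(x_\gamma)}\subset S_{k+4}$ and $\Lambda_1(z)\subset B_{5w}(\gamma)$. This is the site assigned to $\om$.

The change at $\gamma$ does not affect $U_{k+2}$. Hence $\om^\gamma$ and $k$ determine the group, and with it $z$. There are at most $P$ choices for $k$ and then $Cw^d$ choices for $\gamma$. This is the required bound on the multiplicity.

Put $v:=(\om_\gamma-\tilde\om_\gamma)u_\gamma$ and $\sigma:=\nm{v^{1/2}\psi}$. We apply Theorem~\ref{t:ucp} with $\Theta=\Lambda_1(z)$ and $O=B_{31w}(\gamma)$, which lies between the layers $S_{k-40}$ and $S_{k+40}$. By \eqref{decay}, \eqref{steep} and \eqref{psi},
\[
\nm\psi_O\le4e^G,\qquad\nm{T\psi}_O\le N_{k'-1}(\psi)\le2e^{-2w^2G}.
\]
The theorem gives
\[
\nm\psi_{B_{\rho_-}(\gamma)}+\nm{T\psi}_O\ge\exp\big(-C(w^{4/3}+G)\log w\big)\ge e^{-w^2G/2}.
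\]
Since $v\ge\kappa u_-$ on $B_{\rho_-}(\gamma)$, we conclude that $\sigma\ge e^{-w^2G}$. By \eqref{steep},
\begin{equation}\label{small}
a_{k'-1}(\psi)\le\eps\sigma.
\end{equation}

\smallskip\noindent\emph{Step 3: the new configuration is not in $\cA$.}
Suppose that $\om':=\om^\gamma\in\cA$, and mark the objects belonging to $\om'$ by a prime. Thus $T'=T-v$. Let $f:=v\psi$, so that $\nm f\le\sigma$. Let $g$ be given by \eqref{free} for $T'$, and put $\vp:=\psi+g\in\cD$. Then $T'\vp=T\psi+(T'g-f)$, and both $g$ and $T'g-f$ are supported in $S_{k+4}$. By \eqref{decay} and \eqref{small},
\[
\cE'_{k+3,k'}(\vp)\le N_{k'}(\psi)+\delta^{1/2}e^{\sqrt\ell}\sigma+be^{-m\ell}\sigma\le2\eps\sigma,
\]
and $a_{k'}(\vp),a_{k'+1}(\vp)\le\eps\sigma$. Lemma~\ref{l:approx}, applied to $\om'$, provides $\psi'\in X_{\om'}$ with $a_i(\vp-\psi')\le C\eps\sigma$ for $k+3\le i\le k'$. In particular, $a_{k'-1}(\psi')\le C\eps\sigma$. The last inequality in \eqref{free} now gives
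\begin{equation}\label{lower}
\ip{v\psi,\psi'}=\sigma^2+\ip{f,g}-\ip{f,\vp-\psi'}\ge(\tfrac34-C\eps)\sigma^2.
\end{equation}

On the other hand, let $\theta$ be a smooth cut-off which equals $1$ on $U_{k'-1}$ and $0$ outside $U_{k'}$, and which varies only in the middle of $S_{k'-1}$. Green's formula reads
\[
\ip{v\psi,\psi'}=\ip{\theta\psi',T\psi}-\ip{\theta\psi,T'\psi'}+\int\nabla\theta\cdot(\psi\nabla\psi'-\psi'\nabla\psi).
\]
Each of the first two terms is bounded by $N_{k'}(\psi)N'_{k'}(\psi')$, because the weights $\delta$ and $\delta^{-1}$ cancel. By \eqref{int} and \eqref{decay}, the whole right-hand side is at most $Ca_{k'-1}(\psi)a_{k'-1}(\psi')\le C\eps^2\sigma^2$. This contradicts \eqref{lower}, since $\sigma>0$.
\end{proof}

\subsection{The number of layers carrying an approximate solution}

\begin{prop}\label{p:layers}
Let $\bA=\{x:r_1\le|x-x_0|\le r_2\}$ with $0\le r_1<r_2\le R$, and let $t\ge1$. Fix arbitrary values of $\om_\gamma$ for $\gamma\notin\bA$. Then, with probability at least $1-2e^{-t}$, every $\vp\in\cD$ satisfies
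\[
\#\big\{\text{layers }S\subset\bA:\ \nm\vp_S^2>\delta\nm\vp^2+\delta^{-1}\nm{T\vp}^2\big\}\le w^{d+8}(Z+t).
\]
\end{prop}

\begin{proof}
Fix an orientation. All but $CP$ of the layers in $\bA$ belong to admissible blocks contained in $\bA$. For such a block, starting at $iP$, let $\xi_i$ be the indicator of $q_{iP}\ge1$. Let $\zeta_i$ be $\xi_i$ times the indicator that the index is not constant on the block.

Let $\mathfrak F_i$ be generated by the $\om_\gamma$ for which $\supp u_\gamma$ meets $U_{iP+2}$. Then $\xi_i$ is $\mathfrak F_i$-measurable and $\zeta_i$ is $\mathfrak F_{i+1}$-measurable. Lemma~\ref{l:swap} gives
\[
\EE(e^{-\zeta_i}\mid\mathfrak F_i)\le\exp(-\tfrac12w^{-d-4}\xi_i).
\]
Thus $\exp\sum_i(\frac12w^{-d-4}\xi_i-\zeta_i)$ has expectation at most $1$. With probability at least $1-e^{-t}$ we therefore have $\sum_i\xi_i\le2w^{d+4}(\sum_i\zeta_i+t)$.

By \eqref{changes}, the index is non-constant on at most $CZ$ blocks. Hence at most $Cw^{d+7}(Z+t)$ layers in $\bA$ have a positive index. With probability at least $1-2e^{-t}$ this holds for both orientations.

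Now let $S$ be a good layer that is counted in the proposition. By \eqref{three}, the norm of $\vp$ on one of the two neighbouring layers is at least $2\nm\vp_S$. Choose the orientation in which $S=S_j$ and this neighbour is $S_{j-1}$. Then
\[
N_{j-1}(\vp)^2\le a_j(\vp)^2+\delta\nm\vp^2+\delta^{-1}\nm{T\vp}^2<2a_j(\vp)^2<a_{j-1}(\vp)^2,
\]
so $q_{j-1}\ge1$. As at most $2Z$ layers are not good, the claim follows.
\end{proof}

\begin{lem}\label{l:count}
Let $t\ge w$. With probability at least $1-e^{-t}$ we have $Z(\lambda)\le w^dt$ for all $\lambda\in I$.
\end{lem}

\begin{proof}
If $Z(\lambda)>w^dt$, there are $\lceil t\rceil$ bad points outside $K'$ at mutual distance larger than $3\ell$. By independence and \eqref{msa}, this has probability at most $(CR^de^{-\ell^{1/4}})^{\lceil t\rceil}\le e^{-2t}$. By the definition of good points, only $Ce^{3\ell}\le e^t$ values of $\lambda$ have to be considered.
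\end{proof}

\begin{cor}[Wegner estimate]\label{c:weg}
For $\lambda\in I$ and $1\le\tau\le R$,
\[
\PP\big(\exists\,\vp\in\cD\setminus\{0\}:\ \nm{T\vp}\le e^{-\tau}\nm\vp\big)\le3\exp\big(-\tau^{3/4}/w^{2d+13}\big).
\]
\end{cor}

\begin{proof}
Put $t:=\tau^{3/4}/w^{2d+12}$. If $t<w$, the bound exceeds $1$. Otherwise $\delta:=e^{-\tau}$ lies in the permitted range. Let $\nm\vp=1$ and $\nm{T\vp}\le\delta$, and choose a unit cube $\Theta$ with $\nm\vp_\Theta\ge cR^{-d/2}$.

Let $\rho:=\tau^{3/4}/w$. For $1\le\dist(z,\Theta)\le\rho$, Theorem~\ref{t:ucp} with $O=\RR^d$ gives
\[
\nm\vp_{B_{\rho_-}(z)}+\delta\ge\exp\big(-C(\rho^{4/3}+\log R)\log R\big)\ge e^{-\tau/4}.
\]
Moving radially outwards from $\Theta$, we find at least $\rho/(2w)=\frac12w^{2d+10}t$ layers with $\nm\vp_S^2>2\delta$. All but one of them lie in $\overline{B_R(x_0)}$. By Proposition~\ref{p:layers} and Lemma~\ref{l:count}, this has probability at most $3e^{-t}$.
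\end{proof}

\section{The multiscale analysis}\label{s:msa}

Call $B_L(x)$ \emph{non-resonant} at $\lambda$ if $\nm\vp\le e^{\sqrt L/2}\nm{(H_\om-\lambda)\vp}$ for all $\vp\in H^2(\RR^d)$ supported in $\overline{B_L(x)}$. The induction step is the usual deterministic argument, cf.\ \cite{vDK}.

\begin{lem}\label{l:det}
Let $L\ge L_1$, $\ell=(\log L)^8$ and $\lambda\in I$. If $B_L(x)$ is non-resonant at $\lambda$ and contains at most $L^{1/3}$ lattice points that are $(\ell,\lambda)$-bad, then $x$ is $(L,\lambda)$-good.
\end{lem}

\begin{proof}
Given $\vp$, let $a(y):=\nm{\chi_y\vp}$ for $y\in\ZZ^d$, and put
\[
F(r):=\max_{|y-x|\le r}a(y),\qquad\nu:=\nm{(H_\om-\lambda)\vp}_{B_L(x)}.
\]
Let $\ell':=\ell+\sqrt d$ and $m':=m(1+\frac12\ell^{-1/8})$. For a good point $y\in B_{L-2\ell'}(x)$, \eqref{good} gives
\[
a(y)\le e^{-m'\ell'}\max_{|y'-y|\le\ell'}a(y')+e^{\sqrt\ell}\nu.
\]
Suppose that $[r,r']\subset[2\rho_+,L-3\ell']$ contains the distance from $x$ of no bad point, and that $m'(r'-r)\ge3\sqrt L$. Iterating the last inequality, we find for $r\le|y-x|\le r'$
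\[
a(y)\le e^{-m'(|y-x|-r)}F(r)+e^{-m'(r'-|y-x|)}F(r'+\ell')+2e^{\sqrt\ell}\nu.
\]
Cut $\vp$ off smoothly at radius $r+\sqrt L/m$. Non-resonance, \eqref{int} and the preceding bound give
\[
F(r)\le CL^{d/2}e^{\sqrt L/2}\Big(e^{-\sqrt L}F(r)+e^{-m'(r'-r)+2\sqrt L}F(r'+\ell')+e^{\sqrt\ell}\nu\Big).
\]
The first term can be absorbed, so
\[
F(r)\le e^{-m'(r'-r)+3\sqrt L}F(r'+\ell')+e^{2\sqrt L/3}\nu.
\]
We can choose at most $L^{1/3}+1$ such intervals, separated by $\ell'$, with total length at least $L-CL^{5/6}$. Chaining the inequalities yields
\[
F(2\rho_+)\le e^{-m'L+CL^{5/6}}\nm\vp_{B_L(x)}+Le^{2\sqrt L/3}\nu.
\]
Since $m'-m_L\ge m/(4\log L)$, this implies \eqref{good} at $\lambda$ with $\frac12e^{-m_LL}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:msa}]
The claim is known for $L\le L_1$. Let $L\ge L_1$, and assume it for the scales in $[L_0,L/2]$. If $B_{4L}(x)\cap K=\emptyset$, then Section~\ref{s:weg} applies with $x_0=x$ and $R=L$. Use Lemma~\ref{l:count} with $t=L^{3/10}$ and Corollary~\ref{c:weg} with $\tau=\sqrt L/2$. The hypotheses of Lemma~\ref{l:det} then fail with probability at most
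\[
\exp(-L^{3/10})+3\exp\big(-cL^{3/8}/w^{2d+13}\big)\le e^{-L^{1/4}}.\qedhere
\]
\end{proof}

\section{Decay of generalised eigenfunctions}\label{s:ef}

From now on, ``large'' and the constants may depend on $R_0$. For large $R$, the results of Section~\ref{s:weg} hold for every centre $x_0$.

A \emph{generalised eigenfunction} is a real solution $\psi\ne0$ of $H_\om\psi=E\psi$ in $H^2_{\rm loc}(\RR^d)$ for which
\[
[\psi]_x:=\nm{(1+|\cdot-x|)^{-d}\psi}<\infty.
\]
The energies $E$ that admit one carry the spectral measure of $H_\om$ \cite[Sect.~C.5]{Si}.

\begin{lem}\label{l:trunc}
Let $x\in\ZZ^d$ and let $R$ be large. With probability at least $1-\exp(-cR^{1/4})$, every generalised eigenfunction with $E\in I$, $[\psi]_x=1$ and $\nm{\chi_x\psi}\ge e^{-\sqrt R}$ satisfies
\begin{equation}\label{tail}
\nm{\chi_y\psi}\le e^{-m|x-y|/4}\qquad\text{for all }y\in\ZZ^d\setminus B_{R/3}(x).
\end{equation}
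In this case there is $\vp\in H^2(\RR^d)$, supported in $B_{R/2+1}(x)$ and equal to $\psi$ on $B_{R/2}(x)$, with
\begin{equation}\label{trunc}
\nm\vp\le R^d,\qquad\nm{(H_\om-E)\vp}\le e^{-\sqrt R}.
\end{equation}
\end{lem}

\begin{proof}
We use the two-box argument of \cite{vDK}. Let $r:=|x-y|/3$. If $B_r(x)$ is resonant at $E\in I$, then $E$ lies within $e^{-\sqrt r/2}$ of a Dirichlet eigenvalue of $H_\om$ in $B_r(x)$. There are at most $Cr^d$ such eigenvalues. Replace each by the nearest point of $I$. These points are independent of the potential in $B_r(y)$, so we may apply Corollary~\ref{c:weg} in $B_r(y)$ to each of them, with $\tau=\sqrt r/2-1$.

Together with Lemmas~\ref{l:count} and~\ref{l:det}, this shows that with probability at least $1-e^{-r^{1/4}}$, for every $E\in I$ one of $x,y$ is $(r,E)$-good. Take the intersection over $y\notin B_{R/3}(x)$.

If $x$ were good, \eqref{good} would give $\nm{\chi_x\psi}\le(1+r)^de^{-mr}<e^{-\sqrt R}$. So $y$ is good, and $\nm{\chi_y\psi}\le(1+4r)^de^{-mr}$. This proves \eqref{tail}. A smooth cut-off and \eqref{int} give \eqref{trunc}.
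\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}\,\textup{(i)} and \textup{(iv)}]
By the Borel--Cantelli lemma, almost surely the conclusion of Lemma~\ref{l:trunc} holds for every $x\in\ZZ^d$ and all large integers $R$. Hence every generalised eigenfunction with energy in $I$ decays at the rate $m/4$ and is an eigenfunction. Together with Lemma~\ref{l:ess}, this proves (i).

Let $(\psi_n)$ be a real orthonormal eigenbasis of the range of $\chi_I(H_\om)$. The trace bound of Section~\ref{s:model} gives
\begin{equation}\label{sum}
\sum_n[\psi_n]_x^2\le C.
\end{equation}
In (iv) we may assume that $x\in\ZZ^d$ and that $\tau$ is large. The eigenfunctions with $\nm{\chi_x\psi_n}<e^{-\tau}[\psi_n]_x$ contribute at most $Ce^{-2\tau}$ to the trace. Take $R=\tau^8$ and fix $\lambda\in J$. On the event of Lemma~\ref{l:trunc}, any other eigenfunction with eigenvalue in $J$ produces a $\vp\ne0$ with $\nm{(H_\om-\lambda)\vp}\le e^{1-\tau}\nm\vp$. Since the trace is bounded by $C$, Corollary~\ref{c:weg} proves (iv).
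\end{proof}

Part (ii) needs an energy-uniform version of Proposition~\ref{p:layers}. Corollary~\ref{c:weg} alone would only give the exponent $3/4$. We therefore cut the eigenfunction where it is smallest, let one side determine the energy, and use the randomness on the other side.

\begin{prop}\label{p:two}
Let $x,y\in\ZZ^d$ with $L:=|x-y|$ large. Let $R:=L^8$, let $\ell,w$ be as in Section~\ref{s:weg}, and put $t:=L/w^{2d+12}$. With probability at least $1-3e^{-t}$, no generalised eigenfunction with $E\in I$ and $[\psi]_x=1$ satisfies both $\nm{\chi_x\psi}\ge e^{-t}$ and $\nm{\chi_y\psi}\ge e^{-t}$.
\end{prop}

\begin{proof}
Assume the event of Lemma~\ref{l:trunc}. Let $\psi$ be such a function, and let $\vp$ be its truncation \eqref{trunc}. Consider the layers $S_j$ about $x_0=x$, in the outward orientation, for $1\le j\le J:=\lfloor L/w\rfloor-2$. Let $\nm\psi_{S_j}$ attain its minimum $a_*$ at $j=j_*$, and write $S_*:=S_{j_*}$. Theorem~\ref{t:ucp} with $\Theta=\Lambda_1(x)$ and $O=B_{8L}(x)$ gives $e^{-L^2}\le a_*\le R^d$.

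Let $\delta$ be the largest number $e^{-n}$, $n\in\mathbb N$, that does not exceed $a_*^2e^{-4\ell}R^{-2d}$. Then $e^{-3L^2}\le\delta\le e^{-4\ell}$. Choose $\lambda\in I\cap(E_*+\delta\ZZ)$ with $|\lambda-E|\le\delta$. By \eqref{trunc},
\begin{equation}\label{above}
\delta\nm\vp^2+\delta^{-1}\nm{(H_\om-\lambda)\vp}^2\le5\delta R^{2d}<a_*^2\le\nm\vp^2_{S_j},\qquad1\le j\le J.
\end{equation}
Define an open set $W$ and an annulus $\bA$ by
\[
\begin{array}{lll}
W:=B_{(j_*+1)w}(x),&\bA:=\{(j_*+2)w\le|\cdot-x|\le(J+1)w\}&\text{if }j_*\le J/2,\\[2pt]
W:=\{j_*w<|\cdot-x|<R\},&\bA:=\{w\le|\cdot-x|\le(j_*-1)w\}&\text{otherwise.}
\end{array}
\]
Then $\bA$ contains at least $L/(3w)$ layers, and the potential in $W$ depends only on sites outside $\bA$.

\smallskip\noindent\emph{The potential in $W$ locates the energy.}
Let $H^s$ be the Dirichlet restriction of $H_\om+s\chi_{S_*}$ to $W$. Fix a deterministic integer $N\le CR^d$ which exceeds the number of eigenvalues of $H^s$ in $(-\infty,E_*+1]$ for all $s\ge0$. Let $\Sigma$ consist of $E_*$ and of these eigenvalues for $s=i/(2N)$, $0\le i\le2N$. It has at most $CR^{2d}$ elements. We claim that
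\begin{equation}\label{pin}
\dist(E,\Sigma)\le C\delta',\qquad\delta':=e^{3t}\delta.
\end{equation}
This is trivial if $\delta'\ge1$. So suppose that $\delta'<1$ and $\dist(E,\Sigma)>\delta'$.

The number of eigenvalues of $H^s$ below $E$ is non-increasing in $s$ and smaller than $N$. Hence it takes the same value at $s\pm1/(2N)$ for some $s=(2i+1)/(2N)$ with $0\le i<N$. Put $Y:=\delta'+\chi_{S_*}/(2N)$. The operators $H^s\pm Y$ have the same number of eigenvalues below $E$, and neither has the eigenvalue $E$. By monotonicity, $H^s+\alpha Y-E$ is invertible for $-1\le\alpha\le1$. So the compact self-adjoint operator $Y^{1/2}(H^s-E)^{-1}Y^{1/2}$ has norm at most $1$, that is,
\[
\nm{Y^{1/2}f}\le\nm{Y^{-1/2}(H^s-E)f}\qquad\text{for all $f$ in the domain of }H^s.
\]
Let $f$ be the part of $\vp$ in $W$, cut off smoothly in the middle of $S_*$. Since $W\setminus S_*$ contains $\Lambda_1(x)$ or $\Lambda_1(y)$, we have $\nm f\ge e^{-t}$. By \eqref{int} and \eqref{trunc}, $(H^s-E)f$ is the sum of a function supported in $S_*$ of norm at most $Ca_*$ and a function of norm at most $e^{-L^4}$. Therefore
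\[
e^t\delta=\delta'e^{-2t}\le CNa_*^2+2e^{-2L^4}/\delta'\le CR^{3d}e^{4\ell}\delta.
\]
This is false for large $L$, and \eqref{pin} follows.

\smallskip\noindent\emph{The union bound.}
There are at most $3L^3$ pairs $(j_*,\delta)$. Fix one, and condition on the sites outside $\bA$. Then $\Sigma$ is fixed, and by \eqref{pin} there are at most $CR^{2d}e^{3t}$ candidates for $\lambda$. Apply Proposition~\ref{p:layers} to each of them, with $5t$ in place of $t$. The total probability of failure is at most $CL^3R^{2d}e^{-2t}\le e^{-t}$.

By Lemma~\ref{l:count}, we may also assume $Z(\lambda)\le w^dt$ for all $\lambda\in I$. Then \eqref{above} implies
\[
\frac L{3w}\le w^{d+8}(w^d+5)\,t,
\]
which contradicts the choice of $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}\,\textup{(ii)}]
It suffices to consider lattice points $x,y$ at a large distance $L$. We always have
\[
Q_\om(x,y;I)\le\sum_n\nm{\chi_x\psi_n}\,\nm{\chi_y\psi_n}\le C.
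\]
On the event of Proposition~\ref{p:two}, the $n$-th term is at most $CL^de^{-t}[\psi_n]_x^2$. Thus \eqref{sum} gives
\begin{equation}\label{final}
\EE\,Q_\om(x,y;I)\le CL^de^{-t}.
\end{equation}
Since $w=\lceil(8\log L)^{16}\rceil$, this proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}\,\textup{(iii)}]
Let $d=1$. We repeat the proof of Proposition~\ref{p:two} with $R=L^8$, but with a large \emph{fixed} $\ell\ge\max\{L_0,R_0\}$. Then $t=L/w^{14}$ is proportional to $L$, and \eqref{final} is the claim. Lemma~\ref{l:trunc} is used as it stands. It remains to justify Proposition~\ref{p:layers} for fixed $\ell$ and to replace Lemma~\ref{l:count}.

Up to Proposition~\ref{p:layers}, the relation between $R$ and $\ell$ and the lower bound on $\delta$ were used only for \eqref{vol} and \eqref{Gbound}. In one dimension a block meets at most $Cw^4$ unit intervals, so \eqref{vol} holds. Moreover, $\nm{\vp'}_{S_j}\le C(a_j(\vp)+\nm{T\vp}_{S_j})$ holds without enlarging $S_j$. By Gronwall's inequality, every $\psi\in X_\om$ satisfies
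\[
a_{k-40}(\psi)\le e^{Cw}\big(a_k(\psi)+\nm{T\psi}_{U_{k+1}}\big)\le2e^{Cw}a_k(\psi).
\]
So $G_k\le Cw$, and \eqref{Gbound} holds.

Next, divide $S_j$ into $Cw$ sufficiently short intervals. If $\vp$ has mean zero on each of them, the derivative bound gives $a_j(\vp)\le\nm{T\vp}_{S_j}\le N_j(\vp)$. Hence $q_j\le Cw$ for all $j$. Let $Z_\bA$ be the number of bad points whose unit interval meets $\bA$. By Lemma~\ref{l:three}(ii), the index changes at most $C(Z_\bA+w)$ times within $\bA$. Therefore Proposition~\ref{p:layers} holds with $Z_\bA+w$ in place of $Z$.

Finally, fix the sites outside $\bA$ and a candidate $\lambda$. Only $C\ell$ lattice points lie within $2\ell$ of $\partial\bA$ or in $K'$. If $Z_\bA+w>wt$, then $\lceil5t\rceil$ of the remaining points of $\bA$ are bad and have mutual distance larger than $3\ell$. The conditional probability of this is at most
\[
\binom{2L+1}{\lceil5t\rceil}e^{-\lceil5t\rceil\ell^{1/4}}\le\big(Cw^{14}e^{-\ell^{1/4}}\big)^{\lceil5t\rceil}\le e^{-5t}.
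\]
We include this event in the union bound over the candidates, in place of Lemma~\ref{l:count}. The rest of the proof is unchanged.
\end{proof}

\appendix
\section{On the infimum of the essential spectrum}\label{s:app}

For a Schr\"odinger operator $H$ with bounded potential, Persson's formula \cite{Pe} states that
\begin{equation}\label{persson}
\inf\sigma_\ess(H)=\sup_{n}\inf\big\{\ip{f,Hf}:f\in C_c^\infty\big(\RR^d\setminus\overline{B_n(0)}\big),\ \nm f=1\big\}.
\end{equation}

\begin{lem}\label{l:ess}
Almost surely, $\inf\sigma_\ess(H_\om)=E_\ess$.
\end{lem}

\begin{proof}
Since $V_\om\ge0$, \eqref{persson} gives $\inf\sigma_\ess(H_\om)\ge E_\ess$. Let $\alpha>0$. Choose $\rho$ and a real $\theta\in C_c^\infty(B_\rho(0))$ with $\nm\theta=1$ and $\nm{\nabla\theta}^2\le\alpha$. With $\theta_y:=\theta(\cdot-y)$,
\[
\int\ip{\theta_yf,H_0\theta_yf}\,dy=\ip{f,H_0f}+\nm{\nabla\theta}^2\nm f^2,\qquad\int\nm{\theta_yf}^2\,dy=\nm f^2.
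\]
By \eqref{persson}, there are therefore normalised functions $f_n$ with $\ip{f_n,H_0f_n}\le E_\ess+2\alpha$, supported in balls of radius $\rho$ that tend to infinity. We may assume that no $\supp u_\gamma$ meets two of these balls.

The events that $V_\om\le\alpha$ on the $n$-th ball are then independent. Their probabilities are bounded away from zero, because $0\in\supp\mu$ and $D'$ is uniformly discrete. Almost surely infinitely many of them occur, and \eqref{persson} yields $\inf\sigma_\ess(H_\om)\le E_\ess+3\alpha$. Let $\alpha\to0$ along a sequence.
\end{proof}

\begin{thebibliography}{AENSS}
\frenchspacing

\bibitem[AENSS]{AENSS} Aizenman, M., Elgart, A., Naboko, S., Schenker, J.H., Stolz, G.: Moment analysis for localization in random Schr\"odinger operators, \emph{Invent. Math.} 163, 343--413 (2006).

\bibitem[AGKW]{AGKW} Aizenman, M., Germinet, F., Klein, A., Warzel, S.: On Bernoulli decompositions for random variables, concentration bounds, and spectral localization, \emph{Probab. Theory Related Fields} 143, 219--238 (2009).

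\bibitem[BKe]{BKe} Bourgain, J., Kenig, C.: On localization in the continuous Anderson--Bernoulli model in higher dimension, \emph{Invent. Math.} 161, 389--426 (2005).

\bibitem[BKl]{BKl} Bourgain, J., Klein, A.: Bounds on the density of states for Schr\"odinger operators, \emph{Invent. Math.} 194, 41--72 (2013).

\bibitem[DSS]{DSS} Damanik, D., Sims, R., Stolz, G.: Localization for one-dimensional, continuum, Bernoulli--Anderson models, \emph{Duke Math. J.} 114, 59--100 (2002).

\bibitem[DiS]{DS} Ding, J., Smart, C.K.: Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice, \emph{Invent. Math.} 219, 467--506 (2020).

\bibitem[vDK]{vDK} von Dreifus, H., Klein, A.: A new proof of localization in the Anderson tight binding model, \emph{Commun. Math. Phys.} 124, 285--299 (1989).

\bibitem[GK1]{GK1} Germinet, F., Klein, A.: Bootstrap multiscale analysis and localization in random media, \emph{Commun. Math. Phys.} 222, 415--448 (2001).

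\bibitem[GK2]{GK2} Germinet, F., Klein, A.: A comprehensive proof of localization for continuous Anderson models with singular random potentials, \emph{J. Eur. Math. Soc.} 15, 53--143 (2013).

\bibitem[GoK]{GoK} Gorodetski, A., Kleptsyn, V.: Non-stationary Anderson localization, arXiv:2403.15970 (2024).

\bibitem[H]{Hu} Hurtado, O.: Localization for non-stationary Anderson models in three dimensions, arXiv:2603.17810 (2026).

\bibitem[I]{Im} Imbrie, J.Z.: Localization and eigenvalue statistics for the lattice Anderson model with discrete disorder, \emph{Rev. Math. Phys.} 33 (2021), arXiv:1705.01916.

\bibitem[K]{Kl} Klein, A.: Unique continuation principle for spectral projections of Schr\"odinger operators and optimal Wegner estimates for non-ergodic random Schr\"odinger operators, \emph{Commun. Math. Phys.} 323, 1229--1246 (2013).

\bibitem[LLZ]{LLZ} Li, L., Liu, S., Zhang, L.: Localization near the edge for the lattice Anderson--Bernoulli model in general dimension, arXiv:2609.30209 (2026).

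\bibitem[LZ]{LZ} Li, L., Zhang, L.: Anderson--Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle, \emph{Duke Math. J.} 171, 327--415 (2022).

\bibitem[LiSZ]{LSZ} Liu, S., Shi, Y., Zhang, Z.: Anderson localization for the hierarchical Anderson--Bernoulli model on $\ZZ^d$, arXiv:2604.18989 (2026).

\bibitem[MRM]{MRM} M\"uller, P., Rojas-Molina, C.: Localisation for Delone operators via Bernoulli randomisation, \emph{J. Anal. Math.}, arXiv:2003.06325.

\bibitem[P]{Pe} Persson, A.: Bounds for the discrete part of the spectrum of a semi-bounded Schr\"odinger operator, \emph{Math. Scand.} 8, 143--153 (1960).

\bibitem[ST]{ST} Seelmann, A., T\"aufer, M.: Band edge localization beyond regular Floquet eigenvalues, \emph{Ann. Henri Poincar\'e} 21, 2151--2166 (2020).

\bibitem[Si]{Si} Simon, B.: Schr\"odinger semigroups, \emph{Bull. Amer. Math. Soc.} 7, 447--526 (1982).

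\end{thebibliography}
\end{document}
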